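\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\bQ}{{\mathbf Q}}
\newcommand{\bS}{{\mathbf S}}
\newcommand{\bY}{{\mathbf Y}}
\newcommand{\bz}{{\mathbf z}}
\newcommand{\tr}{{\mathrm{tr}}}
\newenvironment{prf}{\noindent{\it Proof\/}:}{$\;\square$\par\medskip}
\newtheorem{thm}{Theorem}[section]
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}

\title[Completeness of the Bethe ansatz on elliptic curves]
{Completeness of the Bethe ansatz for antiperiodic IRF models
and the eight-vertex model}
\author{Claude}
\date{Autonomous unpublished manuscript}

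\begin{document}
\begin{abstract}
We determine the spectrum of the IRF model with antiperiodic boundary
conditions for all parameters at which its weights are defined. The
eigenvalues and their multiplicities are given by a fibre of an elliptic
Wronski map. The quadratic equations of Felder and Schorr still describe
the spectrum when inhomogeneities coincide, and the eigenspaces remain
one-dimensional. The same method proves the completeness of the Bethe
ansatz for the periodic eight-vertex model of any length, even or odd.
For the homogeneous eight-vertex model we characterize the eigenvalues
at every non-trivial anisotropy, roots of unity included.
\end{abstract}
\maketitle

\section{Introduction}

Separation of variables reduces the eigenvalue problem of a transfer
matrix to finitely many algebraic equations. It requires the columns of
the lattice to carry inhomogeneities in general position. The homogeneous
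model, which is the one of interest in statistical mechanics, is
therefore out of its direct reach. It also leaves open whether every
eigenvalue comes from a theta function solution of Baxter's difference
equation, that is, whether the Bethe ansatz is complete.

For the elliptic interaction-round-a-face (IRF) model with antiperiodic
boundary conditions and an odd number $n$ of columns, the variables were
separated by Felder and Schorr. They proved \cite[Theorem 4.2]{FS} that
the eigenvalues are the solutions of $n$ quadratic equations in a space
of theta functions, provided that the differences $z_i-z_j$ of the
inhomogeneities avoid $0$ and $\pm2\eta$ modulo the periods. Under the
same hypothesis, Niccoli \cite{N} and Niccoli and Terras \cite{NT}
related this model to the periodic eight-vertex model of odd length.
Levy-Bencheton, Niccoli and Terras \cite{LNT} proved that Baxter's
equation gives the whole spectrum for variants of the IRF model with $n$
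even. For $n$ odd, completeness is obtained in \cite{LNT,NT} only after
an extra term is added to Baxter's equation. The question for the equation
itself is left open there.

For the periodic eight-vertex model of even length the question goes back
to Baxter \cite{B72,B73,B02}. Bazhanov and Mangazeev \cite{BM} studied it
by means of the quantum Wronskian. Recently Jiang, Liu, Miao and Tan
\cite{JLMT} conjectured that, for the homogeneous chain of even length at
generic $\eta$, the eigenvalues are exactly the common solutions of
Baxter's equation and of the first fusion relation. They checked this
numerically for $n\leq12$, showed that the conditions are equivalent to a
Wronskian equation, and announced a proof for a later paper. Odd lengths
and roots of unity lie outside their setting. In the rational case,
completeness and simplicity of the spectrum are theorems of Mukhin,
Tarasov and Varchenko \cite{MTV}; see also \cite{PS,CLV}.

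Here we remove the hypothesis on the inhomogeneities. Theorem \ref{t-irf}
gives the spectrum of the antiperiodic IRF model, with multiplicities, for
all $z_i$ and all $\eta$ at which the weights are defined. It shows that
the Bethe ansatz is complete. It also shows that, when some of the $z_i$
coincide, the quadratic equations still characterize the eigenvalues
and the eigenspaces are one-dimensional. Theorems \ref{t-8v} and
\ref{t-eig} are the corresponding results for the eight-vertex model of
any length. They exclude an explicit finite set of values of $\eta$
modulo the periods. Theorem \ref{t-all} characterizes the eigenvalues
at these values as well. It proves the conjecture of \cite{JLMT} and
extends it to odd length and to all roots of unity.

Two ideas are taken from \cite{MTV}: comparing the algebra of transfer
matrices with a fibre of a Wronski map, and working over symmetric
functions of the $z_i$. The eight-vertex model has no highest weight
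vector, so we make the comparison differently. The source of the
Wronski map is irreducible, so one eigenvalue of Bethe form suffices to
produce all the others. The space of states is then a Cohen--Macaulay
module on this variety, and this determines the eigenspaces.

In Section 2 we define the transfer matrices and describe how they depend
on the inhomogeneities. In Section 3 we introduce the Wronski map and
compute its degree. Section 4 treats the eight-vertex model, and Section 5
deduces the theorem on IRF models. Roots of unity are the subject of
Section 6. An appendix contains the local identities that we use.

\section{Transfer matrices}

\subsection{Notation}
Let $\mathrm{Im}\,\tau>0$, $\Gamma=\Z+\tau\Z$ and $E=\C/\Gamma$. Let
$\theta=\theta_1,\theta_2,\theta_3,\theta_4$ be the Jacobi theta
functions, normalized so that $\theta(z+1)=-\theta(z)$ and
$\theta(z+\tau)=-e^{-\pi i(2z+\tau)}\theta(z)$. Our parameters are $\eta$
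and $\bz=(z_1,\dots,z_n)$. We always assume $2\eta\notin\Gamma$. After a
translation of the spectral parameter we may suppose that $\sum z_i=0$.
Put
\[
P(z)=\prod_{i=1}^n\theta(z-z_i),\qquad
e_1(z)=1,\qquad e_\tau(z)=e^{-\pi in(z+\tau/2)}.
\]
The index $\gamma$ will run over $\{1,\tau\}$. Let $\Theta$ be the
$n$-dimensional space of entire functions with
$f(z+\gamma)=(-1)^ne_\gamma(z)^2f(z)$. Each of its elements is a multiple
of $P$ for some $\bz$. We write $\sigma_x,\sigma_y,\sigma_z$ for the Pauli
matrices, $\Pi$ for the flip of $\C^2\otimes\C^2$, and
$\langle u,v\rangle=u_1v_2-u_2v_1$.

\medskip
\noindent{\bf Definition.}
The number $\eta$ is \emph{admissible} if $k\eta\notin\Gamma$ for all
$k\equiv n\bmod2$ with $0<k\leq n$. The point $\bz$ is \emph{nonresonant}
if $z_i-z_j\notin2\eta+\Gamma$ for all $i,j$. It is \emph{grouped} if
coordinates that are congruent modulo $\Gamma$ carry consecutive indices.
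A function \emph{has a complete string} if it vanishes on a set
$x+2\eta\Z$.
\medskip

The homogeneous point $\bz=0$ is nonresonant and grouped. The function $P$
has no complete string if $\bz$ is nonresonant, or if $2\eta$ has order
greater than $n$ in $E$.

We shall impose two conditions on a function $\epsilon\in\Theta$. The
first is that Baxter's equation
\begin{equation}\label{e-B}
\epsilon(z)Q(z)=P(z+\eta)Q(z-2\eta)+P(z-\eta)Q(z+2\eta)
\end{equation}
have a solution of a prescribed kind. The second is that
\begin{equation}\label{e-F}
\frac{\epsilon(z+\eta)\epsilon(z-\eta)-P(z+2\eta)P(z-2\eta)}{P(z)}
\quad\text{is entire.}
\end{equation}
Condition \eqref{e-F} consists of $n$ quadratic equations for $\epsilon$:
at a zero of $P$ of order $k$, the first $k$ Taylor coefficients of the
numerator vanish. For distinct $z_i$ these are the equations of \cite{FS}.

\subsection{The two models}
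Let $n$ be odd. The space of states of the IRF model has a basis of $2^n$
paths $|a\rangle=|a_1,\dots,a_{n+1}\rangle$ with $|a_i-a_{i+1}|=1$ and
$a_{n+1}=-a_1$. With $[a]=\theta(2\eta a)$ and $s=\pm1$, the non-zero
weights are
\begin{align*}
w(d+s,d+2s,d+s,d\,|\,u)&=\theta(u-\eta),\\
w(d+s,d,d-s,d\,|\,u)&=\theta(u+\eta)\,[d-s]/[d],\\
w(d+s,d,d+s,d\,|\,u)&=-\theta(2\eta)\,\theta(u+\eta+2\eta sd)/[sd],
\end{align*}
and the transfer matrix is
\[
T(z)|a\rangle=\sum_b\prod_{i=1}^n
w(a_{i+1},a_i,b_i,b_{i+1}\,|\,z-z_i)\,|b\rangle .
\]
This is the commuting family of \cite[Section 4]{FS}, with evaluation
points $z_i-\eta$, multiplied by $P(z-\eta)$. The heights that occur are
the half-odd integers with $|a|\leq n/2$. So $\eta$ is admissible exactly
when no denominator vanishes, and we assume this whenever $T$ is used. (In
the excluded case $2\eta\in\Gamma$ the third weight is zero and $T=0$.)

For any $n$, the eight-vertex model \cite{B} is defined by
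\[
L(u)=\frac{\theta(2\eta)}2\left(\frac{\theta_1(u)}{\theta_1(\eta)}
-\frac{\theta_4(u)}{\theta_4(\eta)}\sigma_x\otimes\sigma_x
-\frac{\theta_3(u)}{\theta_3(\eta)}\sigma_y\otimes\sigma_y
-\frac{\theta_2(u)}{\theta_2(\eta)}\sigma_z\otimes\sigma_z\right).
\]
Its transfer matrices
$t(z)=\tr_0\,L^{(01)}(z-z_1)\cdots L^{(0n)}(z-z_n)$ commute with each other
and with $\sigma_z^{\otimes n}$ and $\sigma_x^{\otimes n}$.

We split $(\C^2)^{\otimes n}$ into sectors $H_\nu$, labelled by
$\nu=(\nu_1,\nu_\tau)$. If $n$ is even, $\nu$ is a pair of signs, and
$H_\nu$ is the joint eigenspace of
$\sigma_z^{\otimes n},\sigma_x^{\otimes n}$ with these eigenvalues. It has
dimension $2^{n-2}$. If $n$ is odd, we use the single label
$\nu=(\sigma_z,\sigma_x)$, and $H_\nu$ is the fixed space of
$\sigma_z^{\otimes n}$. It has dimension $2^{n-1}$, and
$(\C^2)^{\otimes n}=H_\nu\oplus\sigma_x^{\otimes n}H_\nu$ consists of two
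copies of the same $t(z)$-module.

\subsection{Dependence on the inhomogeneities}
Let $\cT$ stand for $T$ or for the restriction of $t$ to $H_\nu$, and let
$H$ be the space on which it acts.

The ratio $w(c,b,a,d|u)/\theta(u)$ has period $1$ and is multiplied by
$e^{\pi i\eta(b^2-c^2-a^2+d^2)}$ under $u\mapsto u+\tau$. Under the same
two shifts $L(u)/\theta(u)$ is conjugated by $\sigma_z$ and by $\sigma_x$,
acting in either one of the factors. Hence the matrix elements of $\cT$
lie in $\Theta$. Moreover, adding lattice vectors to the $z_i$ changes
$T/P$ and $t/P$ by a constant conjugation. This conjugation permutes the
sectors, and preserves each of them if the lattice vectors have sum zero.

For $1\leq i<n$ let $\check R_i(u)$ be $\Pi L(u-\eta)/\theta(u-2\eta)$
acting on the factors $i,i+1$. In the IRF model let it be the operator
that replaces $a_{i+1}$ by $a$ with coefficient
$w(a_{i+1},a_i,a,a_{i+2}|u-\eta)/\theta(u-2\eta)$. We have
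$\check R_i(0)=1$. We use the Yang--Baxter equation and unitarity
\cite{B,FV} in the following form. The operators
$R_{(i,i+1)}(\bz)=\check R_i(z_{i+1}-z_i)$ extend to a meromorphic family
$R_p(\bz)$, indexed by permutations $p$, with $R_{\mathrm{id}}=1$ and
\begin{equation}\label{e-R}
R_{pp'}(\bz)=R_p(p'\bz)R_{p'}(\bz),\qquad
R_p(\bz)\,\cT(z;\bz)=\cT(z;p\bz)\,R_p(\bz).
\end{equation}
At a nonresonant point all $R_p$ are regular and invertible. Such a point
may therefore be assumed to be grouped.

By an eigenvalue we mean a joint eigenvalue $\epsilon\in\Theta$. Its
multiplicity is the dimension of the generalized eigenspace. The list
$(\epsilon_j)$ of eigenvalues is determined by the polynomial
$\det(1-\ell(\cT))=\prod_j(1-\ell(\epsilon_j))$ in $\ell\in\Theta^*$.
It thus depends continuously on $\eta$ and $\bz$. By the above and by
continuity, the list $(\epsilon_j/P)$ depends on $\bz$ only through
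$[P]\in\PP(\Theta)$. For $c\neq0$ we call the $c\epsilon_j$ the
\emph{eigenvalues at $cP$}. In the same way, on a chart
$B=\{f\in\Theta:f(z_0)=1\}$ of $\PP(\Theta)$ we rescale $P$ and $\cT$
together so that $P\in B$.

\begin{lemma}\label{l-descent}
Near a grouped point $\bz^0$ there is a holomorphic matrix $g(\bz)$, with
$g(\bz^0)=1$, such that $g\cT g^{-1}$ is a holomorphic function of
$P\in B$.
\end{lemma}

\begin{prf}
After adding fixed lattice vectors we may suppose that congruent
coordinates of $\bz^0$ are equal. The stabilizer $\mathfrak S$ of $\bz^0$
is then generated by adjacent transpositions. So for $p\in\mathfrak S$ the
matrix $R_p$ is regular at $\bz^0$ and equals $1$ there. Put
$g=|\mathfrak S|^{-1}\sum_{p\in\mathfrak S}R_p$. By \eqref{e-R},
$g(p\bz)R_p(\bz)=g(\bz)$, so $g\cT g^{-1}$ is $\mathfrak S$-invariant.
Near $\bz^0$, the map $\bz\mapsto[P]$ is the quotient by $\mathfrak S$.
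\end{prf}

\section{The Wronski map}

\subsection{Bethe pairs}
Let $U_\nu$ be the space of entire functions with
\[
Q(z+\gamma)=e_\gamma(z)\,\nu_\gamma\,Q(z).
\]
If $n=2m$ they are scalar theta functions of order $m$, and
$\dim U_\nu=m$. If $n$ is odd they take values in $\C^2$. The first
component is then any theta function of order $n$ for the lattice
$\Z+2\tau\Z$ with $Q_1(z+1)=Q_1(z)$ and
$Q_1(z+2\tau)=e^{-2\pi in(z+\tau)}Q_1(z)$, and the second is
$Q_1(z+\tau)/e_\tau(z)$. So $\dim U_\nu=n$.

Let $\cN$ be the cone of pairs of $2\times2$ matrices that are multiples
of one nilpotent matrix. It is irreducible of dimension three, and $0$ is
its only singular point.

\medskip
\noindent{\bf Definition.}
A \emph{Bethe pair} of type $\nu$ is an entire function
$\bQ=(Q_1,Q_2):\C\to\C^2$ with linearly independent components, such that
\begin{equation}\label{e-A}
\bQ(z+\gamma)=e_\gamma(z)A_\gamma\bQ(z),\qquad
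A_\gamma=\begin{cases}\nu_\gamma,& n\text{ odd},\\
\nu_\gamma(1+K_\gamma)\text{ with }(K_1,K_\tau)\in\cN,& n\text{ even}.
\end{cases}
\end{equation}
We denote by $X_\nu$ the set of these pairs modulo $\C^\times$ if $n$ is
odd, and modulo $GL_2(\C)$ if $n$ is even.
\medskip

For $n$ odd, $X_\nu=\PP(U_\nu)$, because $\sigma_z$ and $\sigma_x$ have no
common eigenvector. For $n$ even, every class has a representative in
which $Q_1\in U_\nu$ and $Q_2/Q_1$ has an elliptic derivative. The periods
of $z$ and $Q_1'/Q_1$ are $(1,\tau)$ and $(0,-\pi in)$, so this means that
\begin{equation}\label{e-tri}
Q_1\in U_\nu,\qquad Q_2\in U_\nu\oplus\C\,zQ_1\oplus\C\,Q_1'.
\end{equation}

With a Bethe pair we associate two elements of $\Theta$,
\[
W_\bQ(z)=\langle\bQ(z+\eta),\bQ(z-\eta)\rangle,\qquad
\epsilon_\bQ(z)=\langle\bQ(z+2\eta),\bQ(z-2\eta)\rangle .
\]
If $W_\bQ=P$, then $\epsilon_\bQ$ and $\bQ$ satisfy \eqref{e-B}, by the
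linear relation between three vectors of $\C^2$. They also satisfy
\eqref{e-F}: by the Pl\"ucker relation the quotient is
$\langle\bQ(z+3\eta),\bQ(z-3\eta)\rangle$. These formulae are well known,
see \cite{PS,BM}. Evaluating \eqref{e-B} at the zeros of $Q_1$ gives the
Bethe ansatz equations.

\subsection{The degree}

\begin{proposition}\label{p-degree}
Let $\eta$ be admissible. Then $X_\nu$ is an irreducible variety of
dimension $n-1$, and $\bQ\mapsto[W_\bQ]$ is a finite map
$W:X_\nu\to\PP(\Theta)$ of degree $\dim H_\nu$. For $n$ odd $X_\nu$ is
smooth. For $n$ even its singular points are those with $K_1=K_\tau=0$.
\end{proposition}

\begin{prf}
Suppose first that $W_\bQ=0$. Then the non-constant function $f=Q_2/Q_1$
has period $2\eta$.

If $n$ is odd, $f(z+1)=-f(z)$ and $f(z+\tau)=1/f(z)$. So $f$ is elliptic
for $\Gamma$ doubled, and $\eta$ has some finite order $k$ in $E$. If $k$
were even, $k\eta\in\Gamma\setminus2\Gamma$ would be a period of $f$. This
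would give $f=-f$ or $f=\pm1/f$, which is absurd. So $k$ is odd, and
$2\eta$ has order $k$ modulo $\Z+2\tau\Z$. Modulo this lattice the poles
of $f$ form a non-empty set of at most $n$ points, stable under $2\eta$.
Thus $k\leq n$, contrary to admissibility.

If $n=2m$, take $\bQ$ as in \eqref{e-tri}. Then $f$ has at most $m$ poles
in $E$, while the order of $2\eta$ exceeds $m$. So $f$ is entire and $f'$
is constant. Since $f$ is periodic it is constant, a contradiction.

Hence $W_\bQ\neq0$ for every Bethe pair. For $n$ odd, $W$ is therefore a
self-map of $\PP^{n-1}$ given by quadratic forms without common zero. It
is finite of degree $2^{n-1}$.

Let $n=2m$. The solutions of \eqref{e-A} are the functions
\[
\bQ=(1+zK_1+K'\partial_z)\bQ^0,\qquad \bQ^0\in U_\nu^2,\quad
\pi inK'=\tau K_1-K_\tau .
\]
So the Bethe pairs form an open subset of $\cN\times U_\nu^2$. If
$W_\bQ(z_0)\neq0$, the orbit of $\bQ$ contains a unique pair for which
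$\bQ(z_0+\eta),\bQ(z_0-\eta)$ is the standard basis. This identifies
$W^{-1}(B)$ with a closed subvariety of $\cN\times U_\nu^2$, and
\begin{equation}\label{e-slice}
GL_2(\C)\times W^{-1}(B)\ \simeq\
\{W_\bQ(z_0)\neq0\}\subset\cN\times U_\nu^2 .
\end{equation}
The assertions on $X_\nu$ follow, and $W$ is an affine map.

Over $\PP(U_\nu)\ni[Q_1]$, the functions $Q_2$ in \eqref{e-tri}, taken
modulo $Q_1$, form the vector bundle
$F=U_\nu/\OO(-1)\oplus\OO(-1)^{\oplus2}$ of rank $m+1$. The bundle
$\PP(F)$ of lines in $F$ maps onto $X_\nu$, bijectively over the smooth
locus. So $W$ is proper, and hence finite.

Since $W_\bQ\ne0$, the Wronskian embeds $F(-1)$ as a subbundle of the
trivial bundle $\Theta$. The quotient has rank $m-1$ and is generated by
$\Theta$. The degree of $W$ is the number of zeros of a generic
$P\in\Theta$ as a section of this quotient, that is, its top Chern number.
If $h$ is the hyperplane class, then $c(F(-1))=(1-h)^m(1-2h)$. The degree
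is therefore the coefficient of $h^{m-1}$ in $(1-h)^{-m}(1-2h)^{-1}$:
\[
\sum_{k=0}^{m-1}\binom{m-1+k}{k}2^{m-1-k}=2^{2m-2}=\dim H_\nu .
\]
\end{prf}

\noindent{\bf Remark.}
The last computation applies equally to the ordinary Wronskian
$Q_1Q_2'-Q_1'Q_2$, which also embeds $F(-1)$ into $\Theta$. Line bundles
of equal positive degree on an elliptic curve are translates of each
other. So we obtain the following fact, needed in Section \ref{s-roots}.
If $\cS$ is such a line bundle, every section of $\cS^2$ has the form
$S_1^2h'$, where $S_1\neq0$ is a section of $\cS$, $h'$ is elliptic and
$hS_1$ is entire.
\medskip

For $x\in W^{-1}[P]$ we put $\epsilon_x=\epsilon_\bQ$, where $\bQ$
represents $x$ and $W_\bQ=P$. We write $\mu(x)$ for the local degree of
$W$ at $x$.

\subsection{Solutions of Baxter's equation}

\begin{lemma}\label{l-rigid}
Let $\eta$ be admissible and let $P$ have no complete string.
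\begin{enumerate}
\item[(i)] The map $x\mapsto\epsilon_x$ is a closed embedding into
$\Theta$ of the disjoint union over $\nu$ of the scheme-theoretic fibres
$W^{-1}[P]\subset X_\nu$.
\item[(ii)] We have $\epsilon_x\neq-\epsilon_{x'}$ for all $x,x'$ in these
fibres.
\item[(iii)] For $\epsilon=\epsilon_x$, $x\in X_\nu$, the solutions of
\eqref{e-B} in $U_\nu$ form a space of dimension one if $x$ is a smooth
point, and of dimension two otherwise.
\end{enumerate}
\end{lemma}

\begin{prf}
Let $W_\bQ=P$ and $\epsilon=\epsilon_\bQ$. The matrix $\Psi(z)$ with
columns $\bQ(z+\eta),\bQ(z-\eta)$ has determinant $P(z)$, and \eqref{e-B}
reads
\[
\Psi(z+2\eta)=\Psi(z)\begin{pmatrix}\epsilon(z+\eta)/P(z)&1\\
-P(z+2\eta)/P(z)&0\end{pmatrix}.
\]
Let $\tilde\bQ$ be another entire solution of \eqref{e-B}, with
multipliers $\tilde A_\gamma$ as in \eqref{e-A}. Its components may be
dependent. Then $M=\tilde\Psi\Psi^{-1}$ has period $2\eta$ and has poles
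only at zeros of $P$. So it is entire. Also
$M(z+\gamma)=\tilde A_\gamma M(z)A_\gamma^{-1}$, so $M$ has polynomial
growth. Being a periodic polynomial, it is constant:
\begin{equation}\label{e-M}
\tilde\bQ=M\bQ,\qquad \tilde A_\gamma M=MA_\gamma .
\end{equation}

For $n$ odd, $M$ is therefore a scalar. For $n$ even, $M=1$ if both pairs
are normalized at $z_0\pm\eta$ as above. The argument is unchanged for
pairs with coefficients in $\C[\delta]/(\delta^2)$ and Wronskian $P$.
So the map in (i) is injective on points and on tangent vectors of a finite
scheme. This proves (i).

If $\tilde\bQ$ solves \eqref{e-B} with $-\epsilon$ instead of $\epsilon$,
then $\tilde\Psi\sigma_z\Psi^{-1}$ changes sign under $z\mapsto z+2\eta$.
It is constant for the same reasons as before, and so it vanishes. This
proves (ii).

For $n$ odd, (iii) is contained in \eqref{e-M}. For $n$ even take
$\tilde\bQ=(Q,0)$. The solutions in $U_\nu$ are then the functions
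$\xi\bQ$, where $\xi$ is a row vector with $\xi K_1=\xi K_\tau=0$.
\end{prf}

We now pass from one solution of Baxter's equation to a pair.

\begin{lemma}\label{l-parts}
Let $\bz$ be nonresonant and let $\epsilon$ satisfy \eqref{e-F}. Let $Q$
be an entire scalar solution of \eqref{e-B} that has a $\Gamma$-invariant
divisor and no complete string. Put
\[
G(z)=\frac{P(z+\eta)}{Q(z)Q(z+2\eta)},\qquad
\Delta f(z)=f(z+2\eta)-f(z).
\]
For $x\in\C$ choose $k\geq0$ with $Q(x-2k\eta)\neq0$, and let $\pi_x$ be
the principal part at $x$ of $\sum_{l=1}^kG(z-2l\eta)$. Then $\pi_x$ does
not depend on $k$. If a meromorphic function $f$ has the principal parts
$\pi_x$, then $Qf$ and $G-\Delta f$ are entire.
\end{lemma}

\begin{prf}
We claim that $y_k=Q(z)Q(z+2k\eta)\sum_{l=0}^{k-1}G(z+2l\eta)$ is entire
for all $k\geq0$. Write $p_k=P(z+(2k+1)\eta)$ and
$\epsilon_k=\epsilon(z+2k\eta)$. By \eqref{e-B},
\[
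p_{k-1}y_{k+1}=\epsilon_ky_k-p_ky_{k-1},\qquad
y_0=0,\quad y_1=p_0,\quad y_2=\epsilon_1 .
\]
Suppose that $k\geq1$ and that $y_0,\dots,y_{k+1}$ are entire. Then
$p_ky_{k+2}$ is entire. By \eqref{e-F}, so is
\[
p_{k-1}y_{k+2}=\frac{\epsilon_k\epsilon_{k+1}-p_{k-1}p_{k+1}}{p_k}\,y_k
-\epsilon_{k+1}y_{k-1}.
\]
Since $p_{k-1}$ and $p_k$ have no common zero, the claim follows.

By the claim, the sums belonging to two choices of $k$ differ by a
function regular at $x$, and $Q\pi_x$ is regular at $x$. Using $k$ at $x$
and $k+1$ at $x+2\eta$, we see that $G-\Delta f$ is regular at $x$.
\end{prf}

For the homogeneous chain of even length at generic $\eta$, the next
statement is established in \cite{JLMT}.

\begin{corollary}\label{c-pair}
Let $\epsilon\in\Theta$, and let $Q\in U_\nu$ be a non-zero solution of
\eqref{e-B}. Assume one of the following.
\begin{enumerate}
\item[(a)] $n$ is odd, $P$ has no complete string, and $W_Q\neq0$.
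\item[(b)] $n$ is even, $\bz$ is nonresonant, \eqref{e-F} holds, and $Q$
has no complete string.
\end{enumerate}
Then $P=W_\bQ$ and $\epsilon=\epsilon_\bQ$ for a Bethe pair $\bQ$ of type
$\nu$. For admissible $\eta$ the last condition in {\rm(a)} and in
{\rm(b)} is automatic.
\end{corollary}

\begin{prf}
In case (a), pairing \eqref{e-B} with $Q(z)$ shows that the elliptic
function $W_Q/P$ has period $2\eta$. It then has no poles and is constant.
We take for $\bQ$ a multiple of $Q$.

In case (b), $G$ is elliptic, so the $\pi_x$ are $\Gamma$-periodic. They
are the principal parts of a linear combination $f$ of translates of
$\theta'/\theta$ and of its derivatives. The entire elliptic function
$G-\Delta f$ is constant, and we make it zero by adding a multiple of $z$
to $f$. Then $\bQ=(Q,-fQ)$ has Wronskian $P$.

In both cases \eqref{e-B} gives $\epsilon=\epsilon_\bQ$. The last assertion
follows from Proposition \ref{p-degree} in case (a). In case (b) it holds
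because $Q$ has only $n/2$ zeros in $E$.
\end{prf}

\section{The eight-vertex model}

\subsection{Completeness}

\begin{thm}\label{t-8v}
Let $\eta$ be admissible and let $n$ and $\bz$ be arbitrary. The
eigenvalues of $t(z)$ on $H_\nu$, listed with multiplicities, are the
functions $\epsilon_x$, where $x$ runs over the fibre
$W^{-1}[P]\subset X_\nu$ and is counted $\mu(x)$ times.
\end{thm}

The proof rests on the following consequence of irreducibility, which
holds for both models.

\begin{lemma}\label{l-spread}
Let $\eta$ be admissible. Suppose that for all $[P]$ in a non-empty open
set, some point $x\in W^{-1}[P]\subset X_\nu$ gives an eigenvalue
$\epsilon_x$ of $\cT$. Then every point of $X_\nu$ does.
\end{lemma}

\begin{prf}
The set of points that give eigenvalues is closed. Over the locus where
$P$ has simple zeros, the $z_i$ are local holomorphic functions of $[P]$.
There our set is analytic, being defined by
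$\det(\ell(\cT)-\ell(\epsilon_x))=0$ for all $\ell\in\Theta^*$. Its image
has an interior point, so its dimension is $n-1$. Since $X_\nu$ is
irreducible, it is all of $X_\nu$.
\end{prf}

\noindent{\it Proof of Theorem \ref{t-8v}:}
Let $q(z)=\phi(z-z_1)\otimes\cdots\otimes\phi(z-z_n)$, with $\phi$ as in
the Appendix. By Proposition \ref{p-app}(i), $q$ satisfies \eqref{e-B}
with $t(z)$ in place of $\epsilon(z)$. Moreover
\[
q(z+1)=\sigma_z^{\otimes n}q(z),\qquad
q(z+\tau)=e_\tau(z)\sigma_x^{\otimes n}q(z).
\]
For $n$ even let $q_\nu$ be the component of $q$ in $H_\nu$. For $n$ odd
let $q_\nu=(q_+,\sigma_x^{\otimes n}q_-)$, where $q_\pm$ are the
components on which $\sigma_z^{\otimes n}=\pm1$. In both cases
$q_\nu\in U_\nu\otimes H_\nu$ satisfies the same equation as $q$. As $z$
and $\bz$ vary, the $z-z_i$ are independent, so the vectors $q(z)$ span
$(\C^2)^{\otimes n}$. Hence $q_\nu\neq0$ for generic $\bz$.

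Fix a generic $\bz$ and a complete flag $(H_j)$ in $H_\nu$ that is stable
under all $t(z)$. Let $j$ be minimal with $q_\nu\in U_\nu\otimes H_j$.
The image of $q_\nu$ in $U_\nu\otimes H_j/H_{j-1}$ is a non-zero solution
of \eqref{e-B} for some eigenvalue $\epsilon$. By Proposition
\ref{p-app}(ii), $\epsilon$ satisfies \eqref{e-F}. By Corollary
\ref{c-pair} it has the form $\epsilon_x$.

Lemma \ref{l-spread} now shows that all the $\epsilon_x$ are eigenvalues.
For generic $P$ there are $\dim H_\nu$ of them, by Proposition
\ref{p-degree}, and they are distinct by Lemma \ref{l-rigid}. This proves
the theorem for generic $P$. Both lists depend continuously on $P$, so it
holds for all $P$. $\square$

\subsection{Eigenspaces}

\begin{thm}\label{t-eig}
Let $\eta$ be admissible and $\bz$ nonresonant. Then the eigenvalues
$\epsilon_x$, taken over all sectors, are pairwise distinct. The
eigenspace of $\epsilon_x$ in $H_\nu$ has the same dimension as the space
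of solutions of \eqref{e-B} in $U_\nu$. This dimension is one, unless $n$
is even and $x$ is a singular point. In that case it is two and
$\mu(x)\geq4$, so the family $t(z)$ is not diagonalizable.
\end{thm}

We begin with a lemma that also applies to both models. The commutative
algebra used below can be found in \cite{BH}.

\begin{lemma}\label{l-free}
Let $Y$ be a reduced variety of pure dimension $n-1$, with a finite map
$Y\to B$ and a regular map $y\mapsto\epsilon_y\in\Theta$. Suppose that
over a generic point of $B$ the $\epsilon_y$ are distinct and form the
list of eigenvalues of $\cT$. Let $\bz$ be grouped, and suppose that
$y\mapsto\epsilon_y$ is a closed embedding of the scheme-theoretic fibre
$Y_P$. Then, near $P$, the sheaf $\OO_B\otimes H$ is the direct image of a
Cohen--Macaulay sheaf $\cM$ of rank one on $Y$, on which $g\cT g^{-1}$
acts as multiplication by $\epsilon_y$. If $y\in Y_P$ is a smooth point of
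$Y$, the generalized eigenspace of $\epsilon_y$ is a free module of rank
one over $\OO_{Y_P,y}$, and the eigenspace is one-dimensional.
\end{lemma}

\begin{prf}
Let $\C[\Theta]$ be the algebra of polynomial functions on $\Theta$. By
Lemma \ref{l-descent}, $\OO_B\otimes\C[\Theta]$ acts on $\OO_B\otimes H$
near $P$, through $g\cT g^{-1}$. By Nakayama's lemma it maps onto the
direct image of $\OO_Y$. An element of the kernel acts by zero at generic
points of $B$, where $\cT$ is diagonalizable with eigenvalues
$\epsilon_y$. So it acts by zero everywhere. This defines $\cM$, and its
generic rank is one.

Each stalk of $\cM$ is a direct summand of a free module over a local ring
of $B$. It therefore has depth $n-1$. If $y$ is smooth, $\cM_y$ is free
over $\OO_{Y,y}$ by the Auslander--Buchsbaum formula. So the generalized
eigenspace $\cM_y/\mathfrak m_P\cM_y$ is isomorphic to $\OO_{Y_P,y}$.
This local algebra is a complete intersection. Hence its socle, which is
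the eigenspace, has dimension one.
\end{prf}

\noindent{\it Proof of Theorem \ref{t-eig}:}
We may take $\bz$ grouped. We apply Lemma \ref{l-free} to
$Y=W^{-1}(B)\subset X_\nu$. In view of Lemma \ref{l-rigid}, only the case
of a singular point $x$ remains.

We first show that $\cM$ is self-dual. The matrix $L$ is symmetric, so the
transpose of $t(z)$ is $\tr_0L^{(0n)}(z-z_n)\cdots L^{(01)}(z-z_1)$. Apply
\eqref{e-R} to the permutation that reverses the order. We obtain an
invertible holomorphic matrix $J(\bz)$ that intertwines $gtg^{-1}$ with
its transpose. Average $J$ over the group $\mathfrak S$ of Lemma
\ref{l-descent}, acting on the argument. The result is a holomorphic
function of $P$. It is still an intertwiner, and its value at the given
point is unchanged. So the direct image of $\cM$ is isomorphic to its
$\OO_B$-dual as a module over $\OO_Y$. By duality for finite maps,
$\cM\simeq\mathcal Hom(\cM,\omega_Y)$ near $x$. On the smooth locus, $\cM$
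is thus a square root of the canonical bundle. Since $\cM$ is
Cohen--Macaulay and the singular locus has codimension three, $\cM$ is the
direct image of its restriction to the smooth locus.

We next count the generators of $\cM_x$. By \eqref{e-slice} we may replace
$Y$ by the product of a small neighbourhood of $0\in\cN$ with a ball. The
map $(v,\alpha)\mapsto(\alpha_1v\langle v,\cdot\rangle,
\alpha_2v\langle v,\cdot\rangle)$ identifies $\cN$ with the affine quotient
of $\C^2\times\C^2$ by $\C^\times$, where $v$ has weight $1$ and $\alpha$
has weight $-2$. In particular
\[
\cN\setminus0=(\C^2\setminus0)^2/\C^\times
\]
is simply connected. So are its intersections with balls around $0$,
because it is a cone. The square root of the canonical bundle is therefore
unique up to isomorphism.

Let $\OO(j)$ be the sheaf of functions of weight $j$. The form
$dv_1dv_2d\alpha_1d\alpha_2$ has weight $-2$, so the canonical bundle is
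$\OO(2)$. Hence $\cM\simeq\OO(1)$. By Hartogs' theorem, sections of
$\OO(1)$ extend across $v=0$ and $\alpha=0$. Their Taylor series show that
$v_1,v_2$ is a minimal system of generators. Thus
$\dim\cM_x/\mathfrak m_x\cM_x=2$. This space is dual to the eigenspace of
the transposed family, which $J$ identifies with the eigenspace of $t(z)$.

Finally, $\mu(x)$ is at least the multiplicity of $Y$ at $x$. This
multiplicity is four, since $\cN$ is the cone over $\PP^1\times\PP^1$
embedded by $\OO(2,1)$. $\square$

\medskip
\noindent{\bf Remark.}
The exceptional case occurs. For $n=4$, let $Q_1,Q_2$ be a basis of
$U_\nu$. The zeros of $W_\bQ$ are four points that differ by half-periods,
and they are nonresonant for admissible $\eta$.

\section{The spectrum of antiperiodic IRF models}

Let $n$ be odd. Let $\mathcal A_P$ be the algebra of functions on the
scheme-theoretic fibre of $W:\PP(U_\nu)\to\PP(\Theta)$ over $[P]$. A finite
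map between smooth varieties of equal dimension is flat, so
$\dim\mathcal A_P=2^{n-1}$.

\begin{thm}\label{t-irf}
Let $n$ be odd, $\eta$ admissible and $\bz$ arbitrary.
\begin{enumerate}
\item[(i)] The eigenvalues of $T(z)$, listed with multiplicities, are the
functions
\[
\pm\bigl(Q_1(z+2\eta)Q_2(z-2\eta)-Q_2(z+2\eta)Q_1(z-2\eta)\bigr),
\]
where $\bQ\in U_\nu$ runs, up to sign, over the solutions of
\[
Q_1(z+\eta)Q_2(z-\eta)-Q_2(z+\eta)Q_1(z-\eta)=\prod_{i=1}^n\theta(z-z_i),
\]
and each solution is counted $\mu([\bQ])$ times.
\item[(ii)] Suppose that $P$ has no complete string. Then
$\epsilon\in\Theta$ is an eigenvalue if and only if Baxter's equation
\eqref{e-B}, for $\epsilon$ or for $-\epsilon$, has a non-zero solution in
$U_\nu$. If in addition $\bz$ is grouped, the $T(z)$ generate an algebra
isomorphic to $\mathcal A_P\times\mathcal A_P$, the space of states is its
regular representation, and all eigenspaces are one-dimensional.
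\item[(iii)] Suppose that $\bz$ is nonresonant, for instance $\bz=0$. Then
all conclusions of {\rm(ii)} hold, and $\epsilon\in\Theta$ is an eigenvalue
if and only if it satisfies \eqref{e-F}. More precisely, the algebra
generated by the $T(z)$ is the quotient of $\C[\Theta]$ by the $n$
quadratic equations \eqref{e-F}.
\end{enumerate}
\end{thm}

\begin{prf}
(i) Conjugation by $|a\rangle\mapsto(-1)^{a_1-1/2}|a\rangle$ sends $T$ to
$-T$. By Proposition \ref{p-app}(iii), $-T$ and $t$ have a common
eigenvalue. So, by Theorem \ref{t-8v}, for every $P$ some $\epsilon_x$ is
an eigenvalue of $T$. By Lemma \ref{l-spread} all the $\epsilon_x$ are
eigenvalues, and then so are all the $-\epsilon_x$. For generic $P$ these
are $2^n$ distinct functions, by Proposition \ref{p-degree} and Lemma
\ref{l-rigid}. They therefore exhaust the spectrum. The general case
follows by continuity.

(ii) The first assertion follows from (i) and Corollary \ref{c-pair}. For
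the second, let $Y$ consist of two copies of $W^{-1}(B)$, mapped to
$\Theta$ by $\epsilon_x$ and by $-\epsilon_x$. This variety is smooth, and
$Y_P$ embeds into $\Theta$ by Lemma \ref{l-rigid}. So $\C[\Theta]$ maps onto
$\mathcal A_P\times\mathcal A_P$, and Lemma \ref{l-free} applies.

(iii) By \eqref{e-R} we may take $\bz$ grouped, so (ii) holds. Let
$Z\subset\Theta$ be the scheme defined by \eqref{e-F}. By the Pl\"ucker
relation it contains $Y_P$, which has length $2^n$. It suffices to show
that $Z$ also has length $2^n$. By B\'ezout's theorem this is so if the
leading forms of its $n$ equations have no common zero $\epsilon\neq0$.

Such a zero is a function $\epsilon\in\Theta$ for which $P(z)$ divides
$\epsilon(z+\eta)\epsilon(z-\eta)$. As $x$ runs over the distinct zeros of
$P$, the points $x\pm\eta$ are pairwise distinct in $E$, by nonresonance.
So the $n$ zeros of $\epsilon$ are $z_i+s_i\eta$ for some signs $s_i$.
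Since $\epsilon/P$ is elliptic, Abel's theorem gives
$\eta\sum s_i\in\Gamma$. This contradicts admissibility.
\end{prf}

\noindent{\bf Remark.}
Nonresonance cannot be dropped from (iii). Let $n=3$, $z_2=z_1+2\eta$, and
let $z_3-z_1$ be generic. The single condition $\epsilon(z_1+\eta)=0$ implies
two of the three quadratic equations, so \eqref{e-F} has a curve of
solutions. The description (i) remains valid.

\begin{corollary}\label{c-real}
Let $\bz=0$. Suppose that $\tau$ is purely imaginary, that $\eta$ is
admissible and that $\bar\eta\equiv\pm\eta\bmod\Gamma$. Then $\mu(x)=1$
for all $x$ over $[P]$. For $n$ even, the family $t(z)$ has $2^n$ distinct
eigenvalues. For $n$ odd, it has $2^{n-1}$ distinct eigenvalues, each
exactly twice, and the family $T(z)$ has $2^n$ distinct eigenvalues.
\end{corollary}

\begin{prf}
Transposing $L(u)$ in the second factor and conjugating by $\sigma_y$ in
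the first gives $-L(-u)$. So the transpose of $t(z)$ is $(-1)^nt(-z)$.
Complex conjugation replaces $(u,\eta)$ by $(\bar u,\bar\eta)$. Changing
the sign of $\eta$ replaces $L(u)$ by $-L(-u)$. Adding a period to $\eta$
multiplies $L$ by a constant and conjugates it by a Pauli matrix in the
first factor. So the span of the $t(z)$ is closed under Hermitian
conjugation, and the family is diagonalizable. Theorems \ref{t-8v} and
\ref{t-eig} give $\mu(x)=1$. The rest follows from these theorems, Theorem
\ref{t-irf} and Lemma \ref{l-rigid}.
\end{prf}

\section{Roots of unity}\label{s-roots}

The eight-vertex model is also defined when $\eta$ is not admissible. The
Wronskian of a Bethe pair can then vanish, and solutions of Baxter's
equation can contain complete strings. This is the source of the
degeneracies studied in \cite{B02,D,FM}. The eigenvalues nevertheless
have a uniform description.

\begin{thm}\label{t-all}
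Let $n\geq1$, let $\eta$ be any number with $2\eta\notin\Gamma$, and let
$\bz$ be nonresonant, for instance $\bz=0$. A function $\epsilon\in\Theta$
is an eigenvalue of $t(z)$ on $H_\nu$ if and only if
\begin{enumerate}
\item[(i)] it satisfies the quadratic equations \eqref{e-F}, and
\item[(ii)] Baxter's equation \eqref{e-B} has a non-zero solution
$Q\in U_\nu$.
\end{enumerate}
\end{thm}

\begin{prf}
An eigenvalue is a limit of eigenvalues for admissible values of $\eta$.
By Theorem \ref{t-8v} these satisfy (i) and (ii), and we may take $Q$ of
norm one. Passing to a subsequence, we see that the conditions are
necessary.

Theorem \ref{t-8v} and continuity in $\eta$ also give the following, for
every $\eta$.
\begin{itemize}
\item[$(*)$] If $\bQ$ is a Bethe pair of type $\nu$ and $W_\bQ\neq0$, then
$\epsilon_\bQ$ is an eigenvalue on $H_\nu$ at $W_\bQ$.
\end{itemize}
Now assume (i) and (ii). By $(*)$ and Corollary \ref{c-pair}, two cases
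remain: $n$ is odd and $W_Q=0$, or $n$ is even and $Q$ has a complete
string. In both cases $2\eta$ has a finite order $N$ in $E$. Let
$E'=\C/(\Gamma+2\eta\Z)$. Below, ``periodic'' means $2\eta$-periodic. We
shall obtain $\epsilon$ as a limit of eigenvalues given by $(*)$.

\smallskip
\emph{Step 1. Removing the strings.}
Let $D$ be the divisor of $Q$; for $n$ odd this means the divisor of
common zeros of $Q_1$ and $Q_2$. Subtract from $D$ the largest periodic
divisor that it contains, and call the result $D_0$. For $n$ even, let $S$
be an entire periodic function with divisor $D-D_0$. For $n$ odd, $Q_2/Q_1$
is periodic, and hence so is the divisor $\mathrm{div}\,Q_1-D_0$. Let $S_1$
be an entire periodic function with this divisor, and let
$S=(S_1,S_1Q_2/Q_1)$. In both cases
\[
Q=Q_0S,
\]
where $S$ is entire and periodic, and $Q_0$ is a scalar solution of
\eqref{e-B}. The divisor of $Q_0$ is $D_0$. It is $\Gamma$-invariant and
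contains no complete string.

Put $s_\gamma(z)=e_\gamma(z)Q_0(z)/Q_0(z+\gamma)$. These functions are
entire and have no zeros. They are periodic, because
$S(z+\gamma)=s_\gamma(z)\nu_\gamma S(z)$. Let $\cS$ and $\cL$ be the bundles
on $E$ with multipliers $s_\gamma\nu_\gamma$ and $(-1)^ns_\gamma^2$. Thus
$\cL=\cS^2$ for $n$ even, and $\cL=\det\cS$ for $n$ odd.

The shift by $2\eta$ acts on sections of $\cS$. Its $N$th power is
multiplication by a scalar function times a product of the $\nu_\gamma$,
and it fixes $S$. So it is the identity; for $n$ odd we use here that
$S_2/S_1$ is not constant. Hence $\cS$ and $\cL$ descend to $E'$, and
sections on $E'$ are the same as periodic sections on $E$.

The degree $n-2\deg D_0$ of $\cL$ on $E$ is positive. For $n$ even this is
because $S$ has zeros. For $n$ odd it is because the degree is odd and
$\langle S',S\rangle$ is a non-zero section.

\smallskip
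\emph{Step 2. A decomposition of $P$.}
Apply Lemma \ref{l-parts} to $Q_0$. The function $G$ is a meromorphic
section of $\cL$, and so are its shifts by multiples of $2\eta$. Since
$H^1(E,\cL)=0$, there is a meromorphic section $f$ of $\cL$ with principal
parts $\pi_x$. Then $G-\Delta f\in H^0(E,\cL)$. The shift has finite
order, so
\begin{equation}\label{e-split}
H^0(E,\cL)=\Delta H^0(E,\cL)\oplus H^0(E',\cL).
\end{equation}
After changing $f$ by a holomorphic section we therefore have
\begin{equation}\label{e-dec}
P(z+\eta)=Q_0(z)Q_0(z+2\eta)\bigl(\Delta f(z)+y(z)\bigr),
\end{equation}
with $Q_0f$ entire and $y\in H^0(E',\cL)$. (The section $y$ is the average
of $G$ over a string. It plays the role of the Drinfeld polynomial,
compare \cite{FM}.)

Keep $Q_0$ and $f$ fixed and let $y$ vary. Define $P$ by \eqref{e-dec}, and
define $\epsilon$ by \eqref{e-B} for $Q_0$. Both depend continuously on
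$y$. So it suffices to prove that $\epsilon$ is an eigenvalue at $P$ when
$y$ is generic. We assume from now on that $y$ has only simple zeros.

\smallskip
\emph{Step 3. Choosing new strings.}
We claim that there are an entire periodic function $\bS=(S_1,S_2)$, in
general different from $S$, and a constant $c$, such that $Q_0\bS$
satisfies \eqref{e-A} and
\begin{equation}\label{e-y}
y=2\langle\bS',\bS\rangle+cS_1^2 .
\end{equation}
Here $c=0$ for $n$ odd, and the $A_\gamma$ are lower triangular for $n$
even.

For $n$ odd, the Riemann--Roch theorem gives
$\dim H^0(E',\cS)\geq\dim H^0(E',\cL)$. The quadratic map
$\bS\mapsto2\langle\bS',\bS\rangle$ between these spaces vanishes only at
$0$, since a non-zero section cannot have a constant direction. So the map
is onto.

For $n$ even, apply the Remark after Proposition \ref{p-degree} on $E'$.
It gives $y=S_1^2h'$, with $S_1\in H^0(E',\cS)$ and $hS_1$ entire. Since
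$\Delta h$ is constant, $h=cz-2h_0$ with $h_0$ periodic. We take
$S_2=h_0S_1$. This proves the claim.

The function $\bS$ has no zero, since by \eqref{e-y} this would be a double
zero of $y$. Let $\mathcal V$ be the rank two bundle on $E$ with the
multipliers $e_\gamma A_\gamma$ of $Q_0\bS$. We get an exact sequence
\[
0\longrightarrow\OO(D_0)\xrightarrow{\ \bS\ }\mathcal V
\xrightarrow{\ \langle\cdot,\bS\rangle\ }\cL(D_0)\longrightarrow0,
\]
where $\OO(D_0)$ has the multipliers of $Q_0$. There is a section $\bY$ of
$\mathcal V$ with
\begin{equation}\label{e-Y}
\langle\bY,\bS\rangle=Q_0f .
\end{equation}
If $D_0\neq0$, this is because $H^1(E,\OO(D_0))=0$. If $D_0=0$, we may
assume by \eqref{e-split} that $f\in\Delta H^0(E,\cL)$, without changing
$\Delta f$. After division by $Q_0$ the sequence commutes with the shift.
The shift acts trivially on $H^1(E,\OO)$, so the connecting map kills $f$.

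\smallskip
\emph{Step 4. The deformation.}
For small $\delta$ put
\[
\bQ_\delta(z)=\begin{pmatrix}1&0\\-\delta cz/2\eta&1\end{pmatrix}
\bigl(Q_0(z)\bS(z)+\delta\bY(z)\bigr).
\]
This function satisfies \eqref{e-A}. By \eqref{e-Y}, \eqref{e-y} and
\eqref{e-dec},
\begin{align*}
\langle\bQ_\delta(z+2\eta+\delta),\bQ_\delta(z-\delta)\rangle
&=\delta\,Q_0(z)Q_0(z+2\eta)
\bigl(2\langle\bS',\bS\rangle+\Delta f+cS_1^2\bigr)+O(\delta^2)\\
&=\delta\,P(z+\eta)+O(\delta^2).
\end{align*}
So for small $\delta\neq0$, $\bQ_\delta$ is a Bethe pair. Let
$\delta P_\delta$ be its Wronskian for the parameter $\eta+\delta$. Then
$P_\delta\to P$. By $(*)$, the model with parameter $\eta+\delta$ has an
eigenvalue $\epsilon_\delta$ at $P_\delta$ whose Baxter equation is solved
by $\bQ_\delta$. Now $\bQ_\delta\to Q_0\bS$, and $Q_0\bS$ solves
\eqref{e-B} because $\bS$ is periodic. Hence
$\epsilon_\delta\to\epsilon$, and $\epsilon$ is an eigenvalue at $P$.
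\end{prf}

\section{Conclusions}

The spectrum of the antiperiodic IRF model is given by two copies of a
fibre of a quadratic map $\PP^{n-1}\to\PP^{n-1}$. This map is finite
whenever the weights of the model are defined, and no condition on the
inhomogeneities is needed. In the absence of resonances the two copies
form exactly the scheme cut out by the equations of Felder and Schorr.
For the eight-vertex model, the same equations together with Baxter's
equation characterize the eigenvalues for every length and every $\eta$
with $2\eta\notin\Gamma$.

Some questions are not answered here. When $\eta$ is not admissible,
Theorem \ref{t-all} gives the eigenvalues but not their multiplicities.
Are these given by counting the solutions $\bS$ in Step 3? For resonant
inhomogeneities we know the multiplicities, but we know the eigenspaces
only under the hypotheses of Theorem \ref{t-irf}(ii). Finally, we have not
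treated higher spins or the twisted boundary conditions of \cite{LNT,NT}.

\appendix
\section{Baxter's vectors}

The identities in this appendix are known. They go back to Baxter
\cite{B73}; for Proposition \ref{p-app}(ii),(iii) see \cite{N,NT}. We
verify them in our normalization. Let
\[
\phi(x)=\bigl(\theta_3(x|2\tau),\theta_2(x|2\tau)\bigr).
\]
This function is even, $\phi(x+1)=\sigma_z\phi(x)$,
$\phi(x+\tau)=e^{-\pi i(x+\tau/2)}\sigma_x\phi(x)$, and
\begin{equation}\label{e-phi}
\langle\phi(x),\phi(y)\rangle=
\theta\Bigl(\frac{x+y}2\Bigr)\theta\Bigl(\frac{x-y}2\Bigr).
\end{equation}
In particular $\phi$ has no zero. For $|a-b|=1$ put
$\psi_{ab}(x)=\phi(x+\eta(a^2-b^2))/[a]$. Note that
\begin{equation}\label{e-val}
L(-\eta)=-\theta(2\eta)\Pi,\qquad L(\eta)=\theta(2\eta)(1-\Pi).
\end{equation}

\begin{lemma}\label{l-local}
For $v\in\C^2$,
\begin{align*}
L(u)\,\phi(\eta)\otimes\phi(u)
&=\theta(u-\eta)\,\phi(\eta)\otimes\phi(u+2\eta),\\
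L(u)\,v\otimes\phi(u)&\equiv\theta(u+\eta)\,v\otimes\phi(u-2\eta)
\mod\phi(\eta)\otimes\C^2 .
\end{align*}
For generic $\eta$ and $x=u+y+\eta$,
\[
L(u)\,\psi_{cd}(x)\otimes\psi_{bc}(y)
=\sum_aw(c,b,a,d\,|\,u)\,\psi_{ba}(x)\otimes\psi_{ad}(y).
\]
\end{lemma}

\begin{prf}
Take the difference of the two sides as a function of $u$. Apply a linear
form to the first factor in the first two identities (in the second, the
form $\langle\phi(\eta),\cdot\rangle$), and to the second factor in the
third. We obtain an entire function $r:\C\to\C^2$ with
\[
r(u+1)=-\sigma_zr(u),\qquad r(u+\tau)=Ce^{-3\pi iu}\sigma_xr(u)
\]
for a constant $C$. Thus $r_1r_2$ is a theta function of order three. If
$r(\pm\eta)=0$, it has four zeros, and then $r=0$.

So it suffices to check the identities at $u=\pm\eta$, using
\eqref{e-val}. All cases are immediate except the third identity with
$b=d$ and $u=\eta$. Changing the sign of all heights if necessary, we may
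suppose that $c=d+1$. By \eqref{e-phi}, both sides are then equal to
$\theta(2\eta)\theta(y+\eta)/[d]$ times the tensor
$(1,0)\otimes(0,1)-(0,1)\otimes(1,0)$.
\end{prf}

\begin{proposition}\label{p-app}
\begin{enumerate}
\item[(i)] The vector $q(z)=\bigotimes_i\phi(z-z_i)$ satisfies
\[
t(z)q(z)=P(z+\eta)q(z-2\eta)+P(z-\eta)q(z+2\eta).
\]
\item[(ii)] We have $t(z_i-\eta)t(z_i+\eta)=P(z_i+2\eta)P(z_i-2\eta)$ for
all $i$.
\item[(iii)] Let $n$ be odd and $\eta$ admissible. The non-zero map
$\Phi|a\rangle=\bigotimes_i\psi_{a_ia_{i+1}}(z_i-\eta)$ satisfies
$t(z)\Phi=-\Phi T(z)$.
\end{enumerate}
\end{proposition}

\begin{prf}
(i) Choose a basis of the auxiliary space that begins with $\phi(\eta)$.
By Lemma \ref{l-local}, each $L^{(0i)}(z-z_i)$ applied to $\phi(z-z_i)$ is a
triangular matrix with vector entries. The trace of the product is the sum
of the two products of diagonal entries.

(ii) By cyclicity of the trace we may take $i=1$. Put $u_k=z_1-z_k$. The
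anti-automorphism $A\mapsto\tr A-A$ of $\mathrm{End}(\C^2)$, applied in the
first factor, sends $L(u)$ to $-L(-u)$. So \eqref{e-val} gives
\begin{align*}
t(z_1-\eta)&=-\theta(2\eta)\,L^{(12)}(u_2-\eta)\cdots L^{(1n)}(u_n-\eta),\\
t(z_1+\eta)&=(-1)^{n-1}\theta(2\eta)\,
L^{(1n)}(-u_n-\eta)\cdots L^{(12)}(-u_2-\eta).
\end{align*}
The claim follows from the unitarity relation
$L(u-\eta)L(-u-\eta)=\theta(2\eta+u)\theta(2\eta-u)$.

(iii) By continuity we may take $\eta$ and $z$ generic. Fix an antiperiodic
path $a$. By \eqref{e-phi}, the two vectors $\psi_{a_{n+1}b_{n+1}}(z)$ with
$b_{n+1}=a_{n+1}\pm1$ form a basis of the auxiliary space. By Lemma
\ref{l-local}, the product of the $L^{(0i)}(z-z_i)$ sends
$\psi_{a_{n+1}b_{n+1}}(z)\otimes\Phi|a\rangle$ to
\[
\sum_{b_1,\dots,b_n}\prod_{i=1}^nw(a_{i+1},a_i,b_i,b_{i+1}\,|\,z-z_i)\;
\psi_{a_1b_1}(z)\otimes\bigotimes_i\psi_{b_ib_{i+1}}(z_i-\eta).
\]
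Since $\psi_{a_1b_1}=-\psi_{a_{n+1},-b_1}$, the trace selects the terms
with $b_{n+1}=-b_1$, with a minus sign.
\end{prf}

\end{document}
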